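\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand\R{\mathbf R}
\newcommand\C{\mathbf C}
\newcommand\Z{\mathbf Z}
\newcommand\T{\mathbf T}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\LL{\mathbb L}
\newcommand\CA{\mathcal A}
\newcommand\CC{\mathcal C}
\newcommand\CD{\mathcal D}
\newcommand\CE{\mathcal E}
\newcommand\CH{\mathcal H}
\newcommand\CK{\mathcal K}
\newcommand\CU{\mathcal U}
\newcommand\CY{\mathcal Y}
\newcommand\CZ{\mathcal Z}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\tr{\operatorname{tr}}
\newcommand\Var{\operatorname{Var}}
\newcommand\KL{\operatorname{KL}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{condition}{Condition}

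\begin{document}

\title{Large deviations for the nodal intersections of random eigenfunctions on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a large deviation theorem for the nodal intersections of a random toral eigenfunction with a curved hypersurface, and for its nodal volume. The speed is the dimension $N$ of the eigenspace, and the rate is given by a mean-field variational formula. The theorem holds in every dimension and for all subgaussian coefficients, and it does not require the eigenvalue to be generic. The proof rests on a structure theorem: every eigenfunction is the sum of one from a list of size $e^{o(N)}$ and a remainder that acts as an independent Gaussian wave.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d=\R^d/\Z^d$ with $d\ge2$. For an eigenvalue $\la^2=4\pi^2m$ of $-\Delta$ put
$$\CE=\{\mu\in\Z^d:|\mu|^2=m\},\qquad N=\#\CE,\qquad e_\mu(x)=e^{2\pi i\langle\mu,x\rangle}.$$
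Let $V$ be the $N$-dimensional space of real eigenfunctions, with the norm $\|\cdot\|$ of $L^2(\T^d)$. We study the zeros of $F\in V$ on a fixed reference set $\CC$.

\begin{condition}[Assumption on $\CC$]\label{cond:C}
$\CC=\gamma([0,1]^k)$, where $\gamma$ is a real analytic immersion of a neighborhood of the cube into $\T^d$ and is injective on the open cube. Either $k=d-1$ and the Gauss--Kronecker curvature vanishes nowhere, or $k=d$ and $\gamma$ is the quotient map, so that $\CC=\T^d$.
\end{condition}

\begin{condition}[Assumption on $m$]\label{cond:m}
$m$ runs through a sequence along which $N\to\infty$ and $N\ge\la^{d-2-o(1)}$.
\end{condition}

For $d=2$ this only asks that $N\to\infty$. It is automatic for $d\ge5$. For $d=3,4$ it holds when $4\nmid m$ and $\CE\neq\emptyset$.

Let $\sigma$ be the volume measure on $\CC$, normalized to have mass one, and set
$$\CZ(F):=\frac{\CH^{k-1}(\{x\in\CC:F(x)=0\})}{\la\,\CH^k(\CC)}.$$
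Thus $\la\CZ(F)$ is the number of nodal intersections if $\CC$ is a curve of unit length in $\T^2$. It is the nodal volume if $\CC=\T^d$.

\subsection{Deterministic results}
For curves in $\T^2$, Bourgain and Rudnick \cite{BR1} proved $\la^{-\eps}\ll\CZ(F)\ll1$ for all nonzero $F\in V$ and large $\la$. In \cite{BR2} they reduced the lower bound $\CZ(F)\gg1$ to a bound for lattice points on short arcs, which is the subject of the recent preprint \cite{Arcs}. We will use the following restriction estimate. It is due to Bourgain and Rudnick for $d=2,3$ and to Gao, Zhang and Zhang in general, and it is trivial for $\CC=\T^d$.

\begin{theorem}[{\cite[Main Theorem]{BR1}, \cite[Theorem 1.1]{GZZ}}]\label{thm:restriction}
Under Condition \ref{cond:C}, every eigenfunction $F$, of any eigenvalue, satisfies $\int_\CC|F|^2d\sigma\ll\|F\|^2$. The constant depends only on $\CC$.
\end{theorem}

Bourgain \cite{B} and Buckley and Wigman \cite{BW} showed that certain deterministic eigenfunctions on $\T^2$ have Gaussian local statistics. Their method needs evenly spread coefficients and bounds on the additive relations in $\CE$ of arbitrary length.

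\subsection{Arithmetic random wave model}
Choose one $\mu$ from each pair $\pm\mu$ in $\CE$, and list the functions $\sqrt2\cos2\pi\langle\mu,x\rangle$ and $\sqrt2\sin2\pi\langle\mu,x\rangle$ as $\phi_1,\dots,\phi_N$. Let $u_j=\mu/|\mu|$ be the direction of $\phi_j$. The random eigenfunction is
\begin{equation}\label{eq:model}
F=\frac1{\sqrt N}\sum_{j=1}^N\xi_j\phi_j,
\end{equation}
where the $\xi_j$ are independent copies of a random variable $\xi$.

\begin{condition}[Assumption on $\xi$]\label{cond:xi}
$\xi$ has mean zero and variance one, and $\E e^{c\xi^2}<\infty$ for some $c>0$. We write $p_\xi=\max_x\P(\xi=x)$.
\end{condition}

For Gaussian $\xi$ the typical fluctuations of $\CZ(F)$ have been studied in detail. See \cite{RW,RoW} for curves in $\T^2$, \cite{MR} for surfaces in $\T^3$, and \cite{KKW,MPRW} for the nodal length. Chang, Nguyen, Nguyen and Vu \cite{CNNV} proved universality of the moments for curves; for discrete $\xi$ their result covers almost all $m$.

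The closest work on rare events is that of Nguyen \cite{N}. For curves in $\T^2$ he proved
$$\P(|\CZ(F)-\E\CZ(F)|\ge\eps)\le e^{-c\eps^9N}\qquad\text{for }N^{-c'}\le\eps\le c'/\log N.$$
This holds for all $m$ if $\xi$ has a bounded density and satisfies a log-Sobolev inequality, and for almost all $m$ if $|\xi|$ is bounded above and below. For fixed $\eps$ it gives $\exp(-cN/\log^9N)$, and Nguyen conjectured that the logarithm is unnecessary.

For the nodal length on $\T^2$, Macci, Rossi and Vidotto \cite{MRV} proved a moderate deviation principle at speeds $o(\log N)$. They posed the large deviation principle as an open problem. Both papers lead to the same question.

\begin{question}
What is the exponential rate, on the scale $N$, of the probability that $\CZ(F)$ is near a given value?
\end{question}

\subsection{Our main results}
Conditions \ref{cond:C}--\ref{cond:xi} are assumed throughout. For $F\in V$ let
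$$\Sigma(F):=\la^{-2}\int_{\T^d}\nabla F\,\nabla F^T dx,\qquad\text{so that}\qquad \Sigma\Big(\sum b_j\phi_j\Big)=\sum b_j^2u_ju_j^T,\quad\tr\Sigma(F)=\|F\|^2.$$
Let $P_x$ be the orthogonal projection onto the tangent space of $\CC$ at $x$. For $A\in V$ and a nonzero positive semidefinite $d\times d$ matrix $\Sigma$ define
\begin{equation}\label{eq:K}
\CK(A,\Sigma):=\int_\CC\frac{e^{-A(x)^2/(2\tr\Sigma)}}{\sqrt{2\pi\tr\Sigma}}\;\E\big|P_x\big(\la^{-1}\nabla A(x)+g_\Sigma\big)\big|\,d\sigma(x),
\end{equation}
where $g_\Sigma$ is a centered Gaussian vector with covariance $\Sigma$. This is the Kac--Rice integral for the sum of $A$ and a stationary Gaussian wave. We put $\CK_0(\Sigma)=\CK(0,\Sigma)$ and $z_0=\CK_0(\mathrm{Id}/d)$. The number $z_0$ is the mean of $\CZ(F)$ for Gaussian $\xi$.

Call a product probability measure $\nu=\nu_1\otimes\dots\otimes\nu_N$ on $\R^N$ \emph{admissible} if each $\nu_j$ is supported on some interval of length $\log N$, and not all $\nu_j$ are point masses. Let $b_j$ and $v_j$ be the mean and variance of $\nu_j$. Let $\KL(\nu_j)$ be its relative entropy with respect to the law of $\xi$. Put
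$$A_\nu=\frac1{\sqrt N}\sum_jb_j\phi_j,\qquad\Sigma_\nu=\frac1N\sum_jv_ju_ju_j^T,\qquad\CK(\nu)=\CK(A_\nu,\Sigma_\nu),\qquad H(\nu)=\frac1N\sum_j\KL(\nu_j),$$
and
$$I_m(U):=\inf\{H(\nu):\nu\text{ admissible},\ \CK(\nu)\in U\}.$$

\begin{theorem}[Large deviations]\label{thm:main}
Fix $\eps>0$ and $0<h<\log(1/p_\xi)$. Uniformly over Borel sets $U\subset[0,\infty]$, with $U^\eps=U+[-\eps,\eps]$,
\begin{align}
\P(\CZ(F)\in U)&\le\exp\big(-N\min\{I_m(U^\eps),h\}+o(N)\big),\label{eq:upper}\\
\P(\CZ(F)\in U^\eps)&\ge\exp\big(-NI_m(U)-o(N)\big)\qquad\text{if }I_m(U)\le h.\label{eq:lower}
\end{align}
\end{theorem}

If $\xi$ has no atoms, then $h$ is arbitrary. For random signs $h$ can be any number below $\log2$, and a nonzero probability is never smaller than $2^{-N}$.

\begin{corollary}\label{cor:LDP}
Suppose that $\xi$ has no atoms and that $I_m(U)$ converges in $[0,\infty]$ for each open interval $U$ with rational endpoints. (Every sequence of $m$ has such a subsequence.) Then $\CZ(F)$ satisfies the large deviation principle at speed $N$, with good rate function $\sup_{U\ni z}\lim_mI_m(U)$.
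\end{corollary}

Near the mean the variational problem can be solved. Suppose that $\tau_m:=N^{-1}\sum_{\mu\in\CE}\delta_{\mu/|\mu|}$ converges weakly to $\tau$. For symmetric matrices $Q$ put
$$\Lambda(r)=\log\E e^{r\xi^2},\qquad\Psi(Q)=\int\Lambda(\langle Qu,u\rangle)\,d\tau(u),\qquad\Psi^*(\Sigma)=\sup_Q\{\tr(Q\Sigma)-\Psi(Q)\}.$$
Define
$$I(z):=\inf\{\Psi^*(\Sigma):\CK_0(\Sigma)=z\},\qquad s^2:=\frac{z_0^2}4\Var(\xi^2)\int\Big(\frac dk\int_\CC|P_xu|^2d\sigma(x)-1\Big)^2d\tau(u).$$
For Gaussian $\xi$ and a curve in $\T^2$, the quantity $s^2/N$ is the leading term of the variance found in \cite{RW}.

\begin{theorem}[The rate near the mean]\label{thm:explicit}\leavevmode
\begin{enumerate}
\item There is $c>0$ such that $\P(|\CZ(F)-z_0|\ge\eps)\le e^{-c\eps^2N}$ for each fixed $\eps\in(0,1)$ and all large $m$.
\item Suppose that $\xi$ is symmetric, $\tau_m\to\tau$ and $s^2>0$. Then $I$ is real analytic near $z_0$, and $I(z_0+\eps)=\eps^2/(2s^2)+O(|\eps|^3)$. For all small $\eps>0$,
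$$\lim_m\frac1N\log\P\big(\pm(\CZ(F)-z_0)\ge\eps\big)=-I(z_0\pm\eps).$$
\end{enumerate}
\end{theorem}

In Nguyen's setting $\CZ(F)$ is bounded, so part (1) gives $\E\CZ(F)\to z_0$ and contains his conjecture. Part (2) says that small deviations come only from a change in the angular distribution of the energy. The nodal length has $s=0$, and there the shift $A_\nu$ is essential.

\begin{theorem}[Nodal length]\label{thm:length}
Let $\CC=\T^2$ and let $\xi$ be Gaussian. There are absolute constants $c,C>0$ such that, for each small $\eps>0$ and all large $N$,
$$e^{-C\eps N}\le\P(\CZ(F)\le z_0-\eps)\le e^{-c\eps N},\qquad e^{-C\sqrt\eps N}\le\P(\CZ(F)\ge z_0+\eps)\le e^{-c\sqrt\eps N}.$$
\end{theorem}

Behind these results is a deterministic statement about all eigenfunctions.

\begin{theorem}[Structure of eigenfunctions]\label{thm:structure}
For each $\eps>0$ and all large $m$ there is a set $\CA\subset V$ with $\#\CA=e^{o(N)}$ and the following property. Every $F\in V$ with $\|F\|=1$ can be written as $F=A+R$, with $A\in\CA$ and $\|R\|\le1$, so that
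$$\|R\|\le\eps\qquad\text{or}\qquad|\CZ(F)-\CK(A,\Sigma(R))|\le\eps.$$
\end{theorem}

So the remainder enters only through the $d\times d$ matrix $\Sigma(R)$, as an independent Gaussian wave would. Proposition \ref{prop:regularity} shows the same for the joint distribution of $F$ and $\nabla F$ on $\CC$.

We note two limitations. We do not evaluate $I_m$ far from the mean, where it involves the non-Gaussian eigenfunctions $A_\nu$ and may depend on the arithmetic of $m$. We also do not treat deviations that shrink with $N$.

\medskip
\noindent{\bf Notations.} Limits are taken as $m\to\infty$. We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$, where $C$ may depend on $\CC$, $\xi$ and parameters that have been declared fixed. Matrices carry the Hilbert--Schmidt norm. For a function $\psi$ on $\CC$ we put
$$\widehat\psi(v)=\int\psi\,\overline{e_v}\,d\sigma,\qquad\Pi\psi=\sum_{\mu\in\CE}\widehat\psi(\mu)e_\mu .$$

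\section{Supporting lemmas and proof method}

We have $\langle\Pi\psi,F\rangle=\int\psi F\,d\sigma$ for $F\in V$. The dual form of Theorem \ref{thm:restriction} gives
\begin{equation}\label{eq:dual}
\|\Pi\psi\|^2=\sum_{\mu\in\CE}|\widehat\psi(\mu)|^2\ll1\qquad\text{whenever }|\psi|\le1.
\end{equation}
The only other arithmetic input is the next lemma.

\begin{lemma}\label{lem:off}
Uniformly over measurable $\psi$ with $|\psi|\le1$,
$$\sum_{\mu,\mu'\in\CE,\ \mu\ne\mu'}|\widehat\psi(\mu-\mu')|^2=o(N).$$
\end{lemma}

\begin{proof}
Let $\CD$ be the set of nonzero differences $\mu-\mu'$, and let $r(v)$ be the number of representations of $v\in\CD$. The sum equals $\sum_\CD r(v)|\widehat\psi(v)|^2$.

Let $d=2$. Then $r(v)\le2$, and for $\CC=\T^2$ we conclude by Parseval's identity. For a curve, Schur's test for the Gram matrix of the $e_v$ and van der Corput's lemma give
$$\sum_{v\in\CD}|\widehat\psi(v)|^2\ll\max_{v\in\CD}\sum_{v'\in\CD}(1+|v-v'|)^{-1/2}.$$
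By Jarn\'ik's theorem \cite{J}, a disc of radius $\la^{1/4}$ contains at most two points of $\CE$ when $\la$ is large. So at most $2N$ points $v'\in\CD$ lie within $\la^{1/4}$ of $v$. They are distinct lattice points, so they contribute $O(N^{3/4})$. The other points contribute $O(N^2\la^{-1/8})=o(1)$, since $N=\la^{o(1)}$.

Let $d\ge3$. There is $p\in[2,4)$ such that
\begin{equation}\label{eq:two}
\sum_{|v|\le\la}|\widehat\psi(v)|^2\ll\la,\qquad\sum_{v\in\Z^d}|\widehat\psi(v)|^p\ll1.
\end{equation}
For $\CC=\T^d$ both bounds follow from Parseval's identity. For a hypersurface, the first is the standard trace inequality, which follows from $\sigma(B(x,1/\la))\ll\la^{1-d}$. The second follows from the extension estimate $L^\infty(\sigma)\to L^p(\R^d)$ and the Plancherel--P\'olya inequality. That estimate holds with $p=2(d+1)/(d-1)$ by the Stein--Tomas theorem, which suffices for $d\ge4$. For $d=3$ it holds for all $p>13/4$, by \cite{G} in positive curvature and \cite{GO} in negative curvature.

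Next we bound $r(v)$. Let $v^*$ be the primitive vector in the direction of $v$. If $\mu,\mu-v\in\CE$, then $2\langle\mu,v\rangle=|v|^2$. So these $\mu$ lie in one translate of the lattice $\Z^d\cap v^\perp$, whose covolume is $|v^*|$. Take a reduced basis $a_1,\dots,a_{d-1}$ of this lattice, ordered by length. Then $1\le|a_i|\ll\la$ and $|a_{d-1}|\gg|v^*|^{1/(d-1)}$.

The $i$th coordinate of $\mu$ takes $O(\la/|a_i|)$ values. Once the coordinates with $i\ge3$ are fixed, we are left with a positive definite binary quadratic equation whose integer coefficients have size $\la^{O(1)}$. It has $\la^{o(1)}$ solutions by the divisor bound. Hence
$$r(v)\le\la^{d-3+o(1)},\qquad\text{and}\qquad r(v)\le\la^{d-3+o(1)}|v^*|^{-1/(d-1)}\quad\text{if }d\ge4.$$

Let $\CD_0=\CD$ if $d=3$, and let $\CD_0=\{v\in\CD:|v^*|\le\la^{1/d}\}$ if $d\ge4$. In both cases $\#\CD_0\le\la^{2+o(1)}$. By H\"older's inequality and the second bound in \eqref{eq:two}, the set $\CD_0$ contributes at most $\la^{d-3+2(1-2/p)+o(1)}$. By the first bound, the remaining $v$ contribute at most $\la^{d-2-1/(d(d-1))+o(1)}$. Both quantities are $o(N)$ by Condition \ref{cond:m}.
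\end{proof}

On the probabilistic side we use the entropy inequality
\begin{equation}\label{eq:DV}
\KL(\nu_j)\ge\int f\,d\nu_j-\log\E e^{f(\xi)}.
\end{equation}

\begin{lemma}\label{lem:cost}
Let $h<\log(1/p_\xi)$. There are $C_h,c_h>0$ such that every product measure with $H(\nu)\le h$ satisfies $\|A_\nu\|^2+\tr\Sigma_\nu\le C_h$ and $\tr\Sigma_\nu\ge c_h$.
\end{lemma}

\begin{proof}
The first bound is \eqref{eq:DV} with $f(x)=cx^2$.

For the second, choose $h'>h$ and $\theta>0$ such that $\P(|\xi-x|\le\theta)\le e^{-h'}$ for all $x$. Let $\alpha_j=\nu_j(|x-b_j|>\theta)$, and let $\alpha$ be the average of the $\alpha_j$. Then $\alpha\le\tr\Sigma_\nu/\theta^2$ by Chebyshev's inequality. Let $\operatorname{ent}$ be the binary entropy function. Passing to the partition into $\{|x-b_j|\le\theta\}$ and its complement gives $\KL(\nu_j)\ge(1-\alpha_j)h'-\operatorname{ent}(\alpha_j)$. By concavity, $h\ge(1-\alpha)h'-\operatorname{ent}(\alpha)$. This bounds $\alpha$ from below.
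\end{proof}

We now describe the local statistics of an eigenfunction. Let $JF=(F,\la^{-1}\nabla F)$, with values in $\R^{1+d}$. Let $\LL_{A,\Sigma}$ be the law of $(x,JA(x)+g)$, where $x$ has law $\sigma$ and $g$ is an independent centered Gaussian vector with covariance $\operatorname{diag}(\tr\Sigma,\Sigma)$. Write $\LL_F=\LL_{F,0}$. Let $\rho$ be the bounded Lipschitz distance between probability measures on $\CC\times\R^{1+d}$.

A \emph{test} is a pair $(w,\omega)$, where $w$ is continuous on $\CC$ with $|w|\le1$ and $\omega=(\omega_0,\omega')\in\R^{1+d}$. To a test we associate
$$LF=\langle\omega,JF\rangle,\qquad\Phi(F)=\int we^{iLF}d\sigma,\qquad q(\Sigma)=\omega_0^2\tr\Sigma+\langle\Sigma\omega',\omega'\rangle.$$
The operator $L$ acts on $V$ with norm at most $|\omega|$, and $\|LF\|^2=q(\Sigma(F))$. Moreover
\begin{equation}\label{eq:char}
\int w(x)e^{i\langle\omega,y\rangle}d\LL_{A,\Sigma}(x,y)=\Phi(A)e^{-q(\Sigma)/2}.
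\end{equation}

If $\|A\|$ and $\tr\Sigma$ are bounded, then $\LL_{A,\Sigma}$ has bounded second moment by Theorem \ref{thm:restriction}. So these laws lie in a compact set that does not depend on $m$. The integrals \eqref{eq:char} are continuous on this set and separate its points. Consequently, \emph{to make two such laws close in $\rho$, it is enough to make the integrals \eqref{eq:char} close for a fixed finite set of tests.}

The proof of Theorem \ref{thm:main} has four steps.
\begin{enumerate}
\item The gradient of $\Phi$ is governed by $\Pi(we^{iLF})$. We remove from this a term linear in $F$ and call the rest $Y(F)$. Adding a Gaussian wave to $F$, however strong, only multiplies $Y(F)$ by a constant. This forces the range of $Y$ to have metric entropy $o(N)$ (Section \ref{sec:prep}).
\item A greedy algorithm writes $F=A+R$ with $R$ almost orthogonal to the range of $Y$. A differential equation then shows that $R$ acts as Gaussian noise (Section \ref{sec:exceptional}).
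\item When the local law of $F$ has a Gaussian component, it determines $\CZ(F)$ (Section \ref{sec:roots}).
\item We condition on $A$ and $\Sigma(R)$, and compare the conditional law with the product of its marginals (Section \ref{sec:completion}).
\end{enumerate}

The principle that gradients of low complexity lead to a mean-field formula is due to Chatterjee and Dembo \cite{CD}; see also \cite{E,A,Y}. Their hypothesis does not hold here. The function $\CZ$ is discontinuous, and even for $\Phi$ the linear part of the gradient has entropy of order $N$.

The covering argument in step (1) adapts the standard proof of the dual Sudakov inequality \cite[Section 3.3]{LT}. Lata\l a \cite{L} used Gaussian smoothing in a related way for multilinear forms. The algorithm in step (2) is that of Frieze and Kannan \cite{FK}. Step (3) uses an idea of \cite{NZ,N}: a cluster of roots makes the function small on a longer interval.

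\section{Proof of Theorem \ref{thm:main}: preparation}\label{sec:prep}

Fix a test and define
$$Y(F):=\Pi(we^{iLF})-i\,\Phi(F)\,LF .$$
This is a complex eigenfunction, and $\|Y(F)\|\ll1+\|F\|$ by \eqref{eq:dual}.

Fix $t>0$. Let $G=tN^{-1/2}\sum g_j\phi_j$, where the $g_j$ are independent standard Gaussians. The field $g=LG$ is stationary and Gaussian. Its covariance is
$$\Gamma(x-y)=\sum_{\mu\in\CE}a_\mu e_\mu(x-y),\qquad0\le a_\mu\le t^2|\omega|^2/N.$$
Its variance $a=\sum a_\mu$ is bounded.

\begin{lemma}\label{lem:noise}
Fix $K$. Then $\|Y(F+G)-e^{-a/2}Y(F)\|\to0$ in probability, uniformly over $\|F\|\le K$.
\end{lemma}

\begin{proof}
Put $\psi=we^{iLF}$, so that $\widehat\psi(0)=\Phi(F)$. Write
$$e^{ig}=e^{-a/2}(1+ig)+\mathcal R,\qquad\text{where}\qquad\E\,\mathcal R(x)\overline{\mathcal R(y)}=e^{-a}\sum_{n\ge2}\frac{\Gamma(x-y)^n}{n!}.$$
The Fourier coefficients of $g$ are uncorrelated. So Lemma \ref{lem:off} gives
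$$\E\|\Pi(\psi g)-\Phi(F)g\|^2=\sum_{\mu\ne\mu'}a_{\mu'}|\widehat\psi(\mu-\mu')|^2=o(1).$$

For the remainder we have
$$\E\|\Pi(\psi\mathcal R)\|^2=e^{-a}\sum_{n\ge2}\frac1{n!}\sum_{\mu,\mu_1,\dots,\mu_n\in\CE}a_{\mu_1}\cdots a_{\mu_n}|\widehat\psi(\mu-\mu_1-\dots-\mu_n)|^2 .$$
For the terms with $\mu\ne\mu_1$, fix $\mu_2,\dots,\mu_n$ and apply Lemma \ref{lem:off} to $\psi e_{\mu_2+\dots+\mu_n}$. These terms add up to $o(1)a^{n-1}$, uniformly in $n$. For the terms with $\mu=\mu_1$, sum over $\mu_2$ first, using \eqref{eq:dual} for a modulation of $\psi$. These terms add up to $O(a^{n-1}/N)$. Hence $\E\|\Pi(\psi\mathcal R)\|^2=o(1)$.

Finally, $\E\Phi(F+G)=e^{-a/2}\Phi(F)$. Again by \eqref{eq:dual},
$$\Var\Phi(F+G)=e^{-a}\sum_{n\ge1}\frac1{n!}\sum_{\mu_1,\dots,\mu_n}a_{\mu_1}\cdots a_{\mu_n}|\widehat\psi(\mu_1+\dots+\mu_n)|^2\ll\frac1N.$$
Since $\E\|g\|^2=a$ is bounded, we conclude that
$$Y(F+G)=e^{-a/2}\big(\Pi\psi+i\Phi(F)g\big)-ie^{-a/2}\Phi(F)(LF+g)+o(1)$$
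in probability. The terms containing $g$ cancel.
\end{proof}

\begin{lemma}\label{lem:entropy}
For fixed $K,\delta>0$, the set $\{Y(F):\|F\|\le K\}$ contains a $\delta$-net of size $e^{o(N)}$.
\end{lemma}

\begin{proof}
Let $Y(F_1),\dots,Y(F_M)$ be a maximal $\delta$-separated subset. Fix $t$ and put
$$B_i=\big\{F\in V:\|Y(F)-e^{-a/2}Y(F_i)\|<\tfrac12\delta e^{-a/2}\big\}.$$
These sets are disjoint. By Lemma \ref{lem:noise}, $\P(F_i+G\in B_i)\ge1/2$ for all $i$ once $m$ is large.

The density of the law of $F_i+G$ with respect to that of $G$ has second moment $\exp(N\|F_i\|^2/t^2)$. By the Cauchy--Schwarz inequality,
$$\P(G\in B_i)\ge\tfrac14\exp(-NK^2/t^2).$$
Thus $M\le4\exp(NK^2/t^2)$ for large $m$. As $t$ is arbitrary, $\log M=o(N)$.
\end{proof}

\section{Exceptional eigenfunctions}\label{sec:exceptional}

This section confines all non-Gaussian behavior to a short list of eigenfunctions.

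\begin{proposition}\label{prop:regularity}
Fix $K,\eps>0$. There is a set $\CA\subset\{A\in V:\|A\|\le2K\}$ with $\#\CA=e^{o(N)}$, and there are closed convex sets $\CU_A\subset\{R\in V:\|R\|\le K\}$ for $A\in\CA$, with the following properties.
\begin{enumerate}
\item Every $F$ with $\|F\|\le K$ lies in $A+\CU_A$ for some $A\in\CA$.
\item If $A\in\CA$, $R\in\CU_A$, and $\Sigma$ is positive semidefinite with $\tr\Sigma\le K^2$, then
$$\rho\big(\LL_{A+R,\Sigma},\ \LL_{A,\Sigma+\Sigma(R)}\big)\le\eps .$$
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a finite set of tests that controls $\rho$ to accuracy $\eps$, and let $\delta>0$ be small. For each test take a $\delta$-net of $\{Y(F):\|F\|\le3K\}$ from Lemma \ref{lem:entropy}. Let $\CY\subset V$ consist of the real and imaginary parts of $L^*y$, over all these tests and all net points $y$. Then $\#\CY=e^{o(N)}$.

For $\|A\|\le2K$ put
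$$\CY_A=\CY\cup\{\la^{-2}\partial_i\partial_jA:1\le i,j\le d\},\qquad\CU_A=\{R:\|R\|\le K,\ |\langle R,E\rangle|\le\delta\text{ for all }E\in\CY_A\}.$$
The elements of $\CY_A$ have norm at most some $B$ that does not depend on $m$ or $\delta$.

We first prove (2), for every $A$ with $\|A\|\le2K$. Let $R\in\CU_A$ and $f(r)=\Phi(A+rR)$ for $0\le r\le1$. Then
\begin{align*}
f'(r)&=i\big\langle\Pi(we^{iL(A+rR)}),LR\big\rangle\\
&=i\langle Y(A+rR),LR\rangle-f(r)\langle LA,LR\rangle-rf(r)\|LR\|^2 .
\end{align*}
The first term is $O(\delta)$, as we see by replacing $Y(A+rR)$ with a nearby net point. The second term is also $O(\delta)$, because $L^*L=-\la^{-2}(\omega_0^2\Delta+\langle\omega',\nabla\rangle^2)$ on $V$. Solving the differential equation gives
$$\Phi(A+R)=\Phi(A)e^{-q(\Sigma(R))/2}+O(\delta).$$
Multiply by $e^{-q(\Sigma)/2}$ and use \eqref{eq:char}. This proves (2) if $\delta$ is small enough.

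For (1), start from $A_0=0$. If $F-A_n\in\CU_{A_n}$, stop. Otherwise choose $E\in\pm\CY_{A_n}$ with $\langle F-A_n,E\rangle>\delta$, and put $A_{n+1}=A_n+\delta B^{-2}E$. Then
$$\|F-A_{n+1}\|^2\le\|F-A_n\|^2-\delta^2B^{-2}.$$
So $\|F-A_n\|\le K$ and $\|A_n\|\le2K$ throughout, and the algorithm stops within $K^2B^2\delta^{-2}$ steps. Each step has at most $2(\#\CY+d^2)$ possible outcomes. The set $\CA$ of all possible outputs therefore has size $e^{o(N)}$.
\end{proof}

\section{Roots over stable and unstable intervals}\label{sec:roots}

\begin{proposition}\label{prop:roots}
Given $K,\kappa,\eps>0$, there is $\delta>0$ such that the following holds for large $\la$. If $\|F\|,\|A\|\le K$, $\kappa\le\tr\Sigma\le K^2$ and $\rho(\LL_F,\LL_{A,\Sigma})\le\delta$, then $|\CZ(F)-\CK(A,\Sigma)|\le\eps$.
\end{proposition}

It suffices to take a sequence of triples $(F,A,\Sigma)$ with $\la\to\infty$ and $\rho(\LL_F,\LL_{A,\Sigma})\to0$, and to prove that $\CZ(F)-\CK(A,\Sigma)\to0$. Under $\LL_{A,\Sigma}$ the first component of the jet has a bounded density. Hence, for each fixed $\eta>0$,
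\begin{equation}\label{eq:small}
\sigma(|F|\le\eta)\ll\eta+o(1).
\end{equation}

Define the envelope $S(x)=\sum_\alpha(2\la)^{-|\alpha|}|\partial^\alpha F(x)|$, the sum being over all multi-indices. Each $\partial^\alpha F$ is an eigenfunction of norm at most $K\la^{|\alpha|}$. So Theorem \ref{thm:restriction} and Taylor's formula give
\begin{equation}\label{eq:S}
\int S^2d\sigma\ll1,\qquad|F(x+\zeta)|\le S(x)e^{2\la(|\zeta_1|+\dots+|\zeta_d|)}\quad(\zeta\in\C^d).
\end{equation}

The image of the boundary of the cube has finite $\CH^{k-1}$-measure and contributes $O(1/\la)$ to $\CZ(F)$. We therefore work in the open cube. Let $D=\la^{-1}P_x\nabla F$. Fix a small $\beta>0$ and a smooth function $0\le\chi\le1$ on $\R^d$ that vanishes for $|y|\le\beta$ and equals one for $|y|\ge2\beta$. Put
$$W(r)=\frac1{\la\CH^k(\CC)}\int_{\{F=r\}\cap\CC}\chi(D)\,d\CH^{k-1}.$$

\subsection{Stable roots}
The tangent vector field $\chi(D)D/|D|$ has divergence $O_\beta(\la S)$, and the level sets of $F$ are smooth on its support. Apply the divergence theorem between the levels $0$ and $r$, where $|r|\le\eta$. By \eqref{eq:small}, \eqref{eq:S} and the Cauchy--Schwarz inequality,
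$$|W(r)-W(0)|\ll_\beta\int_{|F|\le\eta}S\,d\sigma+\frac1\la\ll\sqrt\eta+o(1).$$

Let $\varphi_\eta$ be a continuous probability density supported in $[-\eta,\eta]$. By the coarea formula,
$$\int\varphi_\eta(r)W(r)\,dr=\int\varphi_\eta(F)\chi(D)|D|\,d\sigma .$$
The right side is the integral against $\LL_F$ of a fixed continuous function of linear growth. Since second moments are bounded, we may replace $\LL_F$ by $\LL_{A,\Sigma}$ at a cost of $o(1)$. By \eqref{eq:K}, the resulting integral is $\CK(A,\Sigma)+O(\beta+\eta)$. Letting $\eta\to0$ after $\la\to\infty$, we obtain
\begin{equation}\label{eq:stable}
W(0)=\CK(A,\Sigma)+O(\beta)+o(1).
\end{equation}

\subsection{Unstable roots}
It remains to show that $\la^{-1}\CH^{k-1}(\{F=0,\ |D|\le2\beta\}\cap\CC)$ is small when $\beta$ is small. The zero set is rectifiable. So this measure is bounded by a constant times the sum, over the $k$ coordinate directions, of the average number of its points on a line in that direction.

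Consider the first direction. For $y\in[0,1]^{k-1}$ put $f(t)=F(\gamma(t/\la,y))$, $0\le t\le\la$, and write $S(t)$ for the envelope at the same point. (If $k=1$ there is no $y$.) We must bound
\begin{equation}\label{eq:goal}
\frac1\la\int\#\{t\in[0,\la]:f(t)=0,\ |f'(t)|\le C\beta\}\,dy.
\end{equation}
Since $\gamma$ is analytic, \eqref{eq:S} gives constants $c_1,C_1$ such that
\begin{equation}\label{eq:growth}
|f(t+\zeta)|\le S(t)e^{C_1|\zeta|}\qquad(0\le t\le\la,\ \zeta\in\C,\ |\zeta|\le c_1\la).
\end{equation}
We use three large parameters $T,M,B$. In the rest of this section, implied constants do not depend on them or on $\beta$.

\smallskip
\emph{Lines with too many roots.} Let $n(y)$ be the number of roots of $f$ in $[0,\la]$. For a suitable constant $C$, the function $u=\la^{-1}\log|F\circ\gamma|-C$ is negative and plurisubharmonic in a fixed complex neighborhood of the cube. By \eqref{eq:small}, $|u(t_0,y_0)|\ll1$ at some point of the cube.

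Consider a negative subharmonic function on a fixed neighborhood of $[0,1]$. Its $L^2[0,1]$-norm and its Riesz mass on $[0,1]$ are both bounded by a constant times its absolute value at any point of $[0,1]$. This follows from the Riesz representation and Harnack's inequality.

Applying this fact in one variable at a time gives $n(y)\ll\la|u(t_0,y)|$ and $\int|u(t_0,y)|^2dy\ll1$. Hence the lines with $n(y)>T\la$ contribute $O(1/T)$ to \eqref{eq:goal}. Assume from now on that $n(y)\le T\la$.

\smallskip
\emph{Crowded intervals.} Divide $[0,\la]$ into intervals with lengths between $1/2$ and $1$. Call an interval \emph{crowded} if it contains at least $M$ roots. Let $n(t,r)$ be the number of roots in $[0,\la]$ within distance $r$ of $t$. Put $C_2=12C_1$ and $c_2=\min(c_1,1)/6$, and assume $M\ge C_2$.

For the center $t$ of a crowded interval, let $r$ be the largest number in $(0,c_2\la]$ with $n(t,r)\ge C_2r$. Then $r\ge M/C_2\ge1$. Let $t'\in[0,\la]$ with $|t'-t|\le r$. The disc of radius $2r$ about $t'$ contains at least $C_2r$ roots. So Jensen's formula on the disc of radius $6r$, together with \eqref{eq:growth}, gives
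$$|f(t')|\le S(t')e^{6C_1r}3^{-C_2r}\le S(t')e^{-M/2}.$$

We also have $n(t,5r)\ll Tr$. This follows from maximality if $5r\le c_2\la$, and from $n(y)\le T\la$ otherwise. By Vitali's covering lemma, the number of roots in crowded intervals is at most a constant times $T$ times the length of $\{t:|f(t)|\le e^{-M/2}S(t)\}$. Their contribution to \eqref{eq:goal} is therefore
$$\ll T\big(\sigma(S>e^{M/4})+\sigma(|F|\le e^{-M/4})\big)\ll Te^{-M/4}+o(1).$$

\smallskip
\emph{The remaining intervals.} Each of these contains fewer than $M$ roots. Those on which $S>B$ throughout contribute $O(M/B^2)$, by \eqref{eq:S}.

On any other interval, \eqref{eq:growth} and Cauchy's estimate give $|f''|\ll B$. A root with $|f'|\le C\beta$ then forces $|f|\ll B\beta^2$ on a subinterval of length $\beta$. By \eqref{eq:small}, such intervals contribute $O(M\beta^{-1}B\beta^2)+o(1)$.

\smallskip
Altogether, \eqref{eq:goal} is
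$$O\big(T^{-1}+Te^{-M/4}+MB^{-2}+MB\beta\big)+o(1).$$
Choose $T$, $M$, $B$ and $\beta$ in this order to make it as small as desired. Together with \eqref{eq:stable}, this proves Proposition \ref{prop:roots}. \qed

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Take $\delta$ from Proposition \ref{prop:roots} with $K=2$ and $\kappa=\eps^2$. Apply Proposition \ref{prop:regularity} with $K=1$, accuracy $\delta$ and $\Sigma=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: completion}\label{sec:completion}

\subsection{The upper bound}
Choose $K$ such that $\P(\|F\|>K)\le e^{-hN}$. Let $\delta$ be given by Proposition \ref{prop:roots} for $K$, $\kappa=c_h$ and $\eps$. Apply Proposition \ref{prop:regularity} with accuracy $\delta/3$. Write each $F$ with $\|F\|\le K$ as $A+R$, using the first $A\in\CA$ for which $R\in\CU_A$.

Partition the event $\{\|F\|\le K,\ \CZ(F)\in U\}$ into cells according to the following data:
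\begin{itemize}
\item the eigenfunction $A$;
\item the cube containing $\Sigma(R)$ in a fixed fine grid;
\item the set of $j$ with $|\xi_j|>\frac12\log N$, and the integer parts of these $\xi_j$.
\end{itemize}
The grid is chosen so that $\rho(\LL_{A,\Sigma},\LL_{A,\Sigma'})\le\delta/3$ whenever $\Sigma$ and $\Sigma'$ lie in the same cube. There are $O(N/\log^2N)$ indices in the third item, and each integer part is $O(\sqrt N)$. So there are $e^{o(N)}$ cells. It suffices to prove that a cell $\Omega$ with $\P(\Omega)\ge e^{-hN}$ satisfies $\P(\Omega)\le\exp(-NI_m(U^\eps))$.

Let $\nu$ be the product of the marginals of $(\xi_1,\dots,\xi_N)$ conditioned on $\Omega$. Relative entropy with respect to a product measure is superadditive, so
\begin{equation}\label{eq:super}
NH(\nu)\le-\log\P(\Omega)\le hN.
\end{equation}
By Lemma \ref{lem:cost}, $\tr\Sigma_\nu\ge c_h$. By the third item, $\nu$ is admissible.

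Put $\bar R=\E(R\mid\Omega)$. By convexity $\bar R\in\CU_A$. Also
$$A_\nu=A+\bar R,\qquad\Sigma_\nu+\Sigma(\bar R)=\E(\Sigma(R)\mid\Omega),$$
and $\|A_\nu\|^2+\tr\Sigma_\nu\le K^2$. Take any $F=A+R$ in $\Omega$. In the chain
$$\LL_F,\qquad\LL_{A,\Sigma(R)},\qquad\LL_{A,\Sigma_\nu+\Sigma(\bar R)},\qquad\LL_{A_\nu,\Sigma_\nu},$$
consecutive laws are within $\delta/3$ of each other. The first and last steps use Proposition \ref{prop:regularity}, and the middle step uses the grid. Proposition \ref{prop:roots} now gives $|\CZ(F)-\CK(\nu)|\le\eps$. Hence $\CK(\nu)\in U^\eps$ and $H(\nu)\ge I_m(U^\eps)$. With \eqref{eq:super}, this proves \eqref{eq:upper}.

\subsection{The lower bound}
Choose an admissible $\nu$ with $\CK(\nu)\in U$ and $H(\nu)\le I_m(U)+1/N$. By Lemma \ref{lem:cost}, $\|A_\nu\|$ is bounded and $\tr\Sigma_\nu$ is bounded above and below. Sample the coefficients in \eqref{eq:model} from $\nu$, and put $R=F-A_\nu$. By Chebyshev's inequality, $\|R\|^2=\tr\Sigma_\nu+o(1)$ in probability.

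Fix a test. Both $LR(x)$ and $LR(x)-LR(y)$ are sums of $N$ independent centered terms of size $O(N^{-1/2}\log N)$. Their characteristic functions at $1$ therefore agree, up to $O(N^{-1/2}\log^3N)$, with those of Gaussians with the same variances.

The covariance of $LR$ is
$$\Gamma_\nu(x,y)=\frac1N\sum_jv_j\,L\phi_j(x)\,L\phi_j(y).$$
It has norm $O(N^{-1/2}\log^2N)$ in $L^2(\T^d\times\T^d)$. By Theorem \ref{thm:restriction} in each variable, it is $o(1)$ in $L^2(\sigma\otimes\sigma)$. Likewise, $\Gamma_\nu(x,x)-q(\Sigma_\nu)$ is an eigenfunction with eigenvalue $4\la^2$ and norm $O(N^{-1/2}\log^2N)$. So it is $o(1)$ in $L^2(\sigma)$. It follows that
$$\E_\nu\Phi(F)=\Phi(A_\nu)e^{-q(\Sigma_\nu)/2}+o(1),\qquad\E_\nu|\Phi(F)|^2=|\Phi(A_\nu)|^2e^{-q(\Sigma_\nu)}+o(1).$$

Thus $\rho(\LL_F,\LL_{A_\nu,\Sigma_\nu})\to0$ in $\nu$-probability. By Proposition \ref{prop:roots}, the event $\Omega=\{\CZ(F)\in U^\eps\}$ has $\nu(\Omega)\to1$. Passing to the partition $\{\Omega,\Omega^c\}$ in the relative entropy gives
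$$NH(\nu)\ge\nu(\Omega)\log\frac1{\P(\Omega)}-\log2 .$$
This proves \eqref{eq:lower}. \qed

\begin{proof}[Proof of Corollary \ref{cor:LDP}]
Applying Theorem \ref{thm:main} to shrinking intervals gives the weak large deviation principle \cite[Theorem 4.1.11]{DZ}. By Lemma \ref{lem:cost}, $\CK(\nu)$ is bounded on $\{H(\nu)\le h\}$ for each $h$. So \eqref{eq:upper} also gives exponential tightness.
\end{proof}

\section{Proof of Theorems \ref{thm:explicit} and \ref{thm:length}}

For an admissible $\nu$ write $A=A_\nu$ and
$$\Sigma=\Sigma_\nu+\Sigma(A)=\frac1N\sum_j(b_j^2+v_j)u_ju_j^T .$$
By the symmetries of $\CE$, we have $N^{-1}\sum u_ju_j^T=\mathrm{Id}/d$.

For small $|r|$ and all real $\theta$, Condition \ref{cond:xi} gives $\log\E e^{r(\xi^2-1)+\theta\xi}\ll r^2+\theta^2$. Use this in \eqref{eq:DV}, with $\theta$ a small multiple of $b_j$ and $r=\langle Qu_j,u_j\rangle$. Take for $Q$ a small multiple of $(\Sigma-\mathrm{Id}/d)/\max(1,\|\Sigma-\mathrm{Id}/d\|)$. We obtain
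\begin{equation}\label{eq:coercive}
H(\nu)\gg\min\big(1,\|\Sigma-\mathrm{Id}/d\|^2\big)+\|A\|^2 .
\end{equation}
Fix a small $h_0\in(0,\log(1/p_\xi))$. If $H(\nu)\le h_0$, then $A$ is small, and $\Sigma$ and $\Sigma_\nu$ are close to $\mathrm{Id}/d$. The function $\CK_0$ is real analytic there.

Write the integrand of \eqref{eq:K}, with matrix $\Sigma_\nu$, as $\Theta_x(JA(x))$. The function $\Theta_x$ is smooth and even, and it grows at most linearly. So $|\Theta_x(y)-\Theta_x(0)|\ll|y|^2$. By Theorem \ref{thm:restriction},
\begin{equation}\label{eq:taylor}
\CK(\nu)=\CK_0(\Sigma_\nu)+O(\|A\|^2)=\CK_0(\Sigma)+O(\|A\|^2)\qquad\text{if }H(\nu)\le h_0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
By \eqref{eq:coercive} and \eqref{eq:taylor}, $|\CK(\nu)-z_0|\ll H(\nu)^{1/2}$ when $H(\nu)\le h_0$. Part (1) now follows from \eqref{eq:upper}.

For part (2), note that $\Psi$ is analytic near $0$ and $\nabla\Psi(0)=\mathrm{Id}/d$. By rotation invariance in each tangent space and homogeneity,
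$$\nabla\CK_0(\mathrm{Id}/d)=\frac{z_0}2\Big(\frac dk\int P_x\,d\sigma-\mathrm{Id}\Big).$$
For small $t$, the implicit function theorem gives an analytic family $Q_t$ with $Q_0=0$ and
$$Q_t=t\,\nabla\CK_0(\Sigma_t),\qquad\text{where }\Sigma_t:=\nabla\Psi(Q_t).$$
Put $z_t=\CK_0(\Sigma_t)$ and $I_t=\tr(Q_t\Sigma_t)-\Psi(Q_t)$. By convexity $I_t=\Psi^*(\Sigma_t)$. Since $\Lambda''(0)=\Var(\xi^2)$,
$$z_t=z_0+s^2t+O(t^2),\qquad I_t=\tfrac12s^2t^2+O(t^3).$$

For small $|r|$, the law of $\xi$ tilted by $e^{r\xi^2}$ is symmetric and uniformly subgaussian. Hence $\log\E e^{r\xi^2+\theta\xi}\le\Lambda(r)+C\theta^2$ for all $\theta$. Insert this in \eqref{eq:DV}, optimize in $\theta$, and use $\tau_m\to\tau$. Uniformly for small $Q$, we get
$$H(\nu)\ge\tr(Q\Sigma)-\Psi(Q)+c\|A\|^2-o(1).$$
Suppose $H(\nu)\le h_0$, and take $Q=Q_t+c'(\Sigma-\Sigma_t)$ with a small constant $c'$. Expanding $\Psi$ about $Q_t$ gives
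$$H(\nu)\ge I_t+\tr\big(Q_t(\Sigma-\Sigma_t)\big)+c''\big(\|\Sigma-\Sigma_t\|^2+\|A\|^2\big)-o(1).$$
On the other hand, \eqref{eq:taylor} and the equation for $Q_t$ give
$$t(\CK(\nu)-z_t)\le\tr\big(Q_t(\Sigma-\Sigma_t)\big)+C|t|\big(\|\Sigma-\Sigma_t\|^2+\|A\|^2\big).$$
Therefore, for small $|t|$,
\begin{equation}\label{eq:tangent}
H(\nu)\ge I_t+t(\CK(\nu)-z_t)-o(1).
\end{equation}

The same choices of $Q$ apply with $\Psi^*(\Sigma)$ in place of $H(\nu)$ and with $A=0$. They show that $\Psi^*(\Sigma)\ge I_t$ whenever $\CK_0(\Sigma)=z_t$. Thus $I(z_t)=I_t$, which gives the analyticity and the expansion of $I$.

By \eqref{eq:tangent} and \eqref{eq:upper}, the tail beyond $z_t$ has probability at most $e^{-NI_t+o(N)}$. For the reverse inequality, let $\nu_j$ be the law of $\xi$ tilted by $\exp(\langle Q_{t'}u_j,u_j\rangle x^2)$ and conditioned on $|x|\le\frac12\log N$. Then $A_\nu=0$, $\CK(\nu)\to z_{t'}$ and $H(\nu)\to I_{t'}$. Apply \eqref{eq:lower} with $t'/t>1$, and let $t'\to t$.
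\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
Here $\Theta=\Theta_x$ does not depend on $x$. If $\Sigma$ has eigenvalues $\frac12(1\pm r)\tr\Sigma$, then
\begin{equation}\label{eq:ellipse}
\CK_0(\Sigma)=\frac{z_0}{2\pi}\int_0^{2\pi}\sqrt{1+r\cos\theta}\,d\theta=z_0\Big(1-\frac{r^2}{16}+O(r^4)\Big),\qquad\CK_0(\Sigma)\le z_0 .
\end{equation}

Let $H(\nu)\le h_0$. We have $\CK(\nu)=\int_{\T^2}\Theta(JA)$. Also $\CK_0(\Sigma)=\E\Theta(g)$, where $g$ is a centered Gaussian vector with the same second moments as $JA$ has on $\T^2$. The function $\Theta(y)$ is a quadratic polynomial plus $O(|y|^4)$. Moreover $\int|JA|^4\ll\|A\|^4$, because each nonzero vector is a difference of points of $\CE$ in at most two ways. Hence
$$\CK(\nu)=\CK_0(\Sigma)+O(\|A\|^4).$$
With \eqref{eq:coercive} and \eqref{eq:ellipse}, this gives $-CH(\nu)\le\CK(\nu)-z_0\le CH(\nu)^2$. Both upper bounds now follow from \eqref{eq:upper}.

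For the lower bounds we apply \eqref{eq:lower} to Gaussian laws $\nu_j$, conditioned to lie within $\frac12\log N$ of their means. The conditioning changes $H(\nu)$ and $\CK(\nu)$ by $o(1)$.

For the lower tail, write $u_j=(\cos\theta_j,\sin\theta_j)$. Let $f_j$ be whichever of the two sequences $\cos2\theta_j$ and $\sin2\theta_j$ has mean square at least $1/2$. Take means zero and variances $1+tf_j$. Then $H(\nu)\ll t^2$ and $t/2\le r\le t$. By \eqref{eq:ellipse}, we may take $t\asymp\sqrt\eps$.

For the upper tail, take all variances equal to one, and take
$$A=\sqrt2\,b\big(\cos2\pi\langle\mu,x\rangle+\cos2\pi\langle\mu^\perp,x\rangle\big)$$
for some $\mu\in\CE$. Then $H(\nu)=b^2+o(1)$. For the matrix $\mathrm{Id}/2$ and $y=(y_0,y')$,
$$\frac{\Theta(y)}{z_0}=\Big(1-\frac{y_0^2}2+\frac{y_0^4}8\Big)\Big(1+\frac{|y'|^2}2-\frac{|y'|^4}{16}\Big)+O(|y|^6).$$
At $y=JA$ the quadratic terms cancel on average over $\T^2$. The averages of $y_0^4$, $y_0^2|y'|^2$ and $|y'|^4$ are $9b^4$, $3b^4$ and $5b^4$. Therefore
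$$\CK(A,\mathrm{Id}/2)=z_0\Big(1+\Big(\frac98-\frac34-\frac5{16}\Big)b^4+O(b^6)\Big)=z_0\Big(1+\frac{b^4}{16}+O(b^6)\Big),$$
and we may take $b^2\asymp\sqrt\eps$.
\end{proof}

\end{document}
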